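\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\sssec}{\subsubsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
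\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Dmod}{\on{D-mod}}
\newcommand{\QC}{\on{QC}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Shv}{\on{Shv}}
\newcommand{\Sat}{\on{Sat}}
\newcommand{\Loc}{\on{Loc}}
\newcommand{\LS}{\on{LocSys}}
\newcommand{\LSH}{\LS^{\cG_Z}_H}
\newcommand{\Hecke}{\on{Hecke}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Eis}{\on{Eis}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Tot}{\on{Tot}}
\newcommand{\oblv}{\on{oblv}}
\newcommand{\id}{\on{id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dR}{\mathrm{dR}}
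\newcommand{\lMod}{\text{-}\mathrm{Mod}}

\title{Spectral action in de Rham metaplectic Langlands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the metaplectic vanishing conjecture of Gaitsgory and Lysenko. For every complex reductive group $G$, every smooth projective curve and every metaplectic parameter, the Hecke action on the category of all twisted D-modules on $\Bun_G$ factors through quasi-coherent sheaves on the moduli of twisted de Rham local systems for the metaplectic dual group. The Betti analogue, which concerns sheaves with nilpotent singular support, was recently proved by Park.

We show that quasi-coherent sheaves on the moduli of local systems are obtained from de Rham factorization homology by killing one exterior power, and that a categorical action descends to this quotient as soon as some Schur functor of one object acts by zero. We then prove that every Hecke functor is killed by a Schur functor, by counting multiplicities of characteristic cycles. Opers and Kac--Moody localization are not used.
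\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \textbf{spectral action} assembles the Hecke functors on a category of automorphic sheaves into an action of quasi-coherent sheaves on a stack of $L$-parameters. It is the geometric form of the passage from automorphic forms to Galois representations.
\medskip

In the \textbf{metaplectic} theory, sheaves on $\Bun_G$ are twisted by a gerbe of finite order. Gaitsgory and Lysenko attached to such a twisting a reductive group $H$ and a $Z_H$-gerbe $\cG_Z$ on the curve. They conjectured that a spectral action exists for twisted D-modules \cite[Conjectures 9.6.2 and 9.6.3]{GL}. Park \cite{Par} recently established the Betti version of this \textbf{metaplectic vanishing conjecture}. Here we prove the conjecture in its original form.

\begin{thm}\label{thm: main}
Let $X$ be a smooth connected projective complex curve, $G$ a connected complex reductive group, and $q$ a metaplectic parameter. The Hecke action on $\Dmod^q(\Bun_G)$ factors uniquely through an action of $\QC(\LSH)$.
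\end{thm}

Here $\Dmod^q(\Bun_G)$ is the category of all twisted D-modules, with no condition on singular support, and $\LSH$ is the derived stack of $\cG_Z$-twisted de Rham $H$-local systems on $X$. The theorem covers all rational Kac--Moody levels.
\medskip

The proof has two new parts:

-- a criterion, in terms of Schur functors, for an action of factorization homology to descend to the moduli of local systems;

-- a proof that Hecke functors satisfy this criterion.

\subsection{Spectral decomposition}

\sssec{The untwisted case}
For untwisted D-modules, the spectral action is Gaitsgory's generalized vanishing theorem \cite[Theorem 4.5.2]{Gai15}. Its proof localizes Kac--Moody modules at the critical level and uses the Feigin--Frenkel center. At other levels this center is trivial, so the method is not available. For sheaves with nilpotent singular support, spectral actions were constructed in \cite{NY, GKRV} in the Betti setting and in \cite{AGKRRV} in the restricted setting.

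\sssec{The metaplectic case}
The main theorem of \cite{Par} lets quasi-coherent sheaves on the stack of twisted Betti local systems act on twisted Betti sheaves with nilpotent singular support. It rests on two facts. Hecke functors on such sheaves are locally constant along the curve, and Betti factorization homology of $\Rep(H)$ equals the category of quasi-coherent sheaves on the stack of local systems.

Neither fact holds for D-modules. The de Rham factorization homology $\cA$ of $\Rep(H)$ acts on $\Dmod^q(\Bun_G)$, but the functor
\[\Loc:\cA\to\QC(\LSH)\]
has a large kernel. The conjecture says that this kernel acts by zero. To our knowledge it has remained open. It is a hypothesis in Bogdanova's results on Whittaker coefficients of arbitrary twisted D-modules \cite{Bog}.

\subsection{Schur functors}
An object $b$ of a symmetric monoidal category is \textbf{Schur-finite} if $\Sch^\lambda(b)=0$ for some partition $\lambda$. A vector bundle has this property, and our first result says that this is the only relation missing from $\cA$.

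\begin{thm}[see Theorem \ref{thm: presentation}]\label{thm: intro presentation}
There are an explicit compact object $a_0\in\cA$ and an integer $r\ge0$ such that $\Loc$ identifies $\QC(\LSH)$ with the quotient of $\cA$ by the tensor ideal generated by $\wedge^{r+1}a_0$. An action of $\cA$ descends to this quotient if and only if some Schur functor of $a_0$ acts by zero.
\end{thm}

\begin{thm}[see Theorem \ref{thm: Schur}]\label{thm: intro Schur}
Every compact object of $\cA$ has a Schur functor which acts by zero on $\Dmod^q(\Bun_G)$.
\end{thm}

\sssec{Why Hecke functors are Schur-finite}
Pretend that $\Bun_G$ is quasi-compact. Then its category of D-modules has a single compact generator $\cQ$. For compact $a\in\cA$, the object $a\star\cQ$ is built from some number $C$ of shifts of $\cQ$, so $a^{\otimes n}\star\cQ$ is built from $C^n$ of them. On the other hand, $a^{\otimes n}\star\cQ$ contains $\Sch^\lambda(a)\star\cQ$ with a multiplicity which can be of size roughly $\sqrt{n!}$. Comparing characteristic cycles, some $\Sch^\lambda(a)\star\cQ$ has a smaller characteristic variety than $\cQ$. Since Hecke functors commute, the argument can be repeated until nothing is left.

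The failure of quasi-compactness is handled by induction on Levi subgroups. The induction produces a Schur functor which kills everything supported on sufficiently unstable bundles.

\subsection{Consequences and scope}
For trivial $q$ we obtain a new proof of Gaitsgory's theorem. We also obtain a Betti statement with no singular support condition (Corollary \ref{cor: Betti}): a constructible Hecke operator whose eigenvalue vanishes at every twisted local system is zero on \emph{all} twisted Betti sheaves. The theorem of \cite{Par} gives this for sheaves with nilpotent singular support. A special case is a metaplectic form of the vanishing theorem of \cite{Gai04}.

Theorem \ref{thm: main} and the main theorem of \cite{Par} concern different sheaf theories, and we do not deduce one from the other. We treat only the unramified situation, and we do not address the metaplectic Langlands equivalence.

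\subsection{Sources of the method}
That exponential growth forces Schur-finiteness, and that Schur-finite objects split after base change, are ideas of Deligne \cite{Del}. The derived form of the second idea (Proposition \ref{prop: points}) is not new: see Hyslop \cite{Hys}, and \cite{BSY} for the case of rings. Counting copies of a generator is the idea behind categorical entropy \cite{DHKK}. The existence of a single compact generator goes back to Bellamy, Gunningham and Raskin \cite{BGR}. Our use of deep Harder--Narasimhan strata follows Drinfeld and Gaitsgory \cite{DG15, DG16}. The metaplectic Satake equivalence \cite{Rei, Zha} and the resulting Hecke action \cite{GL, Par} are used as inputs, in the form stated in Sect.~\ref{ssec: Satake}.

\section{Preliminaries}

\subsection{Category theory}

\sssec{}
The ground field and the coefficient field are both $\C$. DG categories are presentable, functors between them are continuous, and gradings are cohomological. We write $\Hom$ for the complex of morphisms. We say \emph{tensor category} and \emph{tensor functor} for symmetric monoidal DG categories and functors. Commutative DG algebras (cdgas) are not assumed connective. For a commutative algebra $R$ in a tensor category $\cB$, we write $\cB_R$ for the category of $R$-modules in $\cB$.

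\sssec{Quotients}\label{sssec: quotients}
A tensor category is \textbf{rigid} if its unit is compact and it is generated under colimits by dualizable objects. Compact and dualizable objects then coincide. If $\cB$ is rigid and $\Sigma$ is a set of compact objects, let $\cB/(\Sigma)$ be the quotient by the localizing tensor ideal generated by $\Sigma$. It is rigid, and it equals $\cB_e$ for an idempotent algebra $e$; see \cite{Nee} and \cite[Sect. 4.8.2]{HA}. Hence a tensor functor out of $\cB$, or an action of $\cB$, factors through $\cB/(\Sigma)$ if and only if it kills $\Sigma$, and the factorization is unique.

\subsection{Schur functors}

\sssec{}
Let $\rho_\lambda$ be the irreducible representation of the symmetric group $\fS_n$ attached to a partition $\lambda$ of $n$. An object $E$ with an action of $\fS_n$ decomposes as $\bigoplus_\lambda\rho_\lambda\otimes E_\lambda$. We say that $E$ has \textbf{width} $\le m$ if $E_\lambda=0$ whenever $\lambda_{m+1}>m$.

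\begin{lemma}\label{lem: width}
\begin{enumerate}
\item The width does not change under twisting by a character of $\fS_n$.
\item If $E$ has a finite equivariant filtration whose graded pieces have width $\le m$, then $E$ has width $\le m$.
\item If $\fS_{n_1}\times\dots\times\fS_{n_s}$ acts on $E$ with width $\le m$ for each factor, then the induced object for $\fS_{n_1+\dots+n_s}$ has width $\le sm$.
\item If $\fS_n\times\fS_n$ acts on $E$ with width $\le m$ for each factor, then the diagonal action has width $\le 2m^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The condition $\lambda_{m+1}>m$ is invariant under transposition, which gives (1). The functor $E\mapsto E_\lambda$ is exact, which gives (2). By \cite{BR}, $\rho_\lambda$ occurs in the $n$-th tensor power of the super vector space $\C^{m|m}$ if and only if $\lambda_{m+1}\le m$. So (3) and (4) follow from $(\C^{m|m})^{\oplus s}=\C^{sm|sm}$ and $\C^{m|m}\otimes\C^{m|m}=\C^{2m^2|2m^2}$.
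\end{proof}

\sssec{}\label{sssec: Schur basics}
For an object $b$ of a tensor category, put $\Sch^\lambda(b)=(b^{\otimes n})_\lambda$. By the Littlewood--Richardson rule, a tensor product of Schur functors of $b$ has a Schur functor of $b$ as a summand. Moreover, if $\lambda\subset\mu$ then $\Sch^\mu(b)$ is a summand of $\Sch^\lambda(b)\otimes b^{\otimes(|\mu|-|\lambda|)}$. Hence $b$ is Schur-finite if and only if the widths of all $b^{\otimes n}$ are bounded.

Schur-finite objects are stable under shifts, retracts, cones and tensor products (see also \cite{Maz}). This follows from Lemma \ref{lem: width}, because for a cofiber sequence $b'\to b\to b''$ the object $b^{\otimes n}$ has an equivariant filtration with associated graded $(b'\oplus b'')^{\otimes n}$.

Given a module category $\cC$, we say that $b$ is \textbf{Schur-finite on} $\cC$ if some $\Sch^\lambda(b)$ acts by zero. Equivalently, the widths of the objects $b^{\otimes n}\star\cF$ are bounded independently of $n$ and of $\cF\in\cC$. The same stability properties hold.

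\sssec{}
A \textbf{periodic field} is a cdga $\K$ with $H^*(\K)=K[\beta^{\pm1}]$, where $K$ is a field and $\deg\beta=2$. A \textbf{point} of a tensor category $\cB$ is a tensor functor $\cB\to\K\lMod$ for a periodic field $\K$. We prove the following in Appendix \ref{app: points}.

\begin{prop}\label{prop: points}
Let $\cB$ be a tensor category with compact unit, generated under colimits, shifts and tensor products by a set of dualizable Schur-finite objects. A dualizable object of $\cB$ which vanishes at every point is zero.
\end{prop}

\subsection{Sheaf theory}

\sssec{Twisted D-modules}\label{sssec: Dmod}
Fix a finite subgroup $A\subset\C^\times$. If $\cG$ is an $A$-gerbe on a stack $\cY$, then $\Dmod^{\cG}(\cY)$ is the direct factor of the category of D-modules on the total space of $\cG$ on which $A$ acts by the tautological character. We use $!$-pullbacks, $*$-pushforwards and the $!$-tensor product, written $\otimes$. They satisfy base change and the projection and K\"unneth formulas.

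For smooth $\cY$, let $\oblv:\Dmod(\cY)\to\QC(\cY)$ be the left forgetful functor, which is a tensor functor. A flat bundle is regarded as a D-module whose image under $\oblv$ lies in degree $0$.

Suppose that $\cY$ is of finite type with affine diagonal. By \cite[Sect. 8]{DG13}, $\Dmod(\cY)$ is compactly generated by the objects induced from coherent sheaves, and its compact objects are bounded with coherent cohomology. We prove the following in Appendix \ref{app: generator}.

\begin{prop}\label{prop: generator}
If $\cY$ is of finite type with affine diagonal, then $\Dmod(\cY)$ is generated by one compact object.
\end{prop}

\sssec{Dimension and multiplicity}\label{sssec: multiplicity}
Let $U$ be a smooth stack of finite type with affine diagonal, and $\cG$ a gerbe on it. Fix a smooth surjection onto $U$ from a smooth affine scheme, and a trivialization of $\cG$ on that scheme. A compact object $\cF\in\Dmod^{\cG}(U)$ pulls back to a bounded complex with coherent cohomology modules.

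Let $\dim\cF$ be the largest dimension of the characteristic variety of one of these modules, with $\dim 0=-\infty$. If $\dim\cF\le d$, let $e_d(\cF)\in\Z_{\ge0}$ be the sum, over all cohomology modules, of the multiplicities of the $d$-dimensional components of their characteristic cycles. For modules of dimension $\le d$, the $d$-dimensional part of the characteristic cycle is additive in short exact sequences. Therefore:
\begin{enumerate}
\item the condition $\dim\le d$ defines a thick subcategory;
\item on this subcategory, $e_d$ is invariant under shifts, additive on direct sums and subadditive on cofiber sequences;
\item $e_d(\cF)=0$ if and only if $\dim\cF<d$.
\end{enumerate}

\section{Twisted factorization homology}

In this section we define the stack $\LSH$, the category $\cA$ and the object $a_0$. We remove the twisting by passing from $X$ to a gerbe over $X$. Throughout this section and the next, $H$ is any reductive group and $\cG_Z$ is any gerbe on $X$ banded by the torsion subgroup of $Z_H(\C)$.

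\subsection{Moduli of twisted local systems}

\sssec{The curve $Y$}\label{sssec: Y}
Fix $x\in X$ and $N\ge1$. Let $Y\to X$ be the $\mu_N$-gerbe of $N$-th roots of the line bundle $\cO(x)$. It is a smooth proper Deligne--Mumford curve, with a line bundle $\cN$ such that $\cN^{N}=\cO(x)$. The powers of $\cN$ generate $\QC(Y)$. We give $\Dmod(Y)$ the $t$-structure for which $\oblv$ is $t$-exact.

The class of $Y$ generates $H^2(X,\mu_N)$. So for $N$ sufficiently divisible, $\cG_Z$ is induced from $Y$ along a homomorphism $\mu_N\to Z_H$. We fix such an identification. Sheaves and D-modules on $Y$ are graded by $\Z/N$ through the inertia, and $\Rep(H)$ is graded through $\mu_N\to Z_H$. We call these gradings the \textbf{weight}. The bundle $\cN$ has weight $1$.

\sssec{}
A $\cG_Z$-twisted local system on $X$ is a section of
\[(Y_{\dR}\times BH)/B\mu_N\to X_{\dR}.\]
With the appropriate sign convention for the $B\mu_N$-action, this is an $H$-local system on $Y$ on which the inertia acts through $\mu_N\to Z_H$. By Tannaka duality, for a connective cdga $R$ the space $\LSH(R)$ consists of the right $t$-exact, weight-preserving tensor functors
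\[\Rep(H)\to R\lMod\otimes\Dmod(Y).\]
This is the derived algebraic stack of \cite[Sect. 8.4]{GL}. For $\sigma\in\LSH(R)$ we write $V_\sigma$ for the image of $V$.

\subsection{The category $\cA$}

\sssec{}\label{sssec: coHom}
We apply the $\underline{\on{coHom}}$ construction of \cite[Sect. 8.2]{AGKRRV} to $\Rep(H)$ and the self-dual tensor category $\Dmod(Y)$. It gives a tensor category
\begin{equation}\label{eq: colimit}
\cA^\flat=\underset{(I\to J)\in\on{TwArr}(\on{fSet})}{\on{colim}}\ \Rep(H)^{\otimes I}\otimes\Dmod(Y^J)
\end{equation}
and a tensor functor $\sE:\Rep(H)\to\cA^\flat\otimes\Dmod(Y)$. Its transition functors are tensor products of representations and direct images along the maps $Y^J\to Y^{J'}$. Composition with $\sE$, or with its external powers, gives two universal properties.
\begin{enumerate}
\item Tensor functors $\cA^\flat\to\cB$ correspond to tensor functors $\Rep(H)\to\cB\otimes\Dmod(Y)$.
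\item Monoidal functors $\cA^\flat\to\cB$ correspond to families of monoidal functors $\Rep(H)^{\otimes I}\to\cB\otimes\Dmod(Y^I)$ which are natural in the finite set $I$.
\end{enumerate}

For a finite-dimensional representation $V$ and a vector bundle $\cL$ on $Y$, put
\[a(V,\cL)=\Gamma\big(Y,\oblv\sE(V)\otimes\cL\big)\in\cA^\flat.\]
Here $\Gamma$ is coherent cohomology, applied to the second tensor factor.

\begin{lemma}\label{lem: rigid}
The category $\cA^\flat$ is rigid. It is generated under colimits, shifts and tensor products by the dualizable objects $a(V,\cL)$.
\end{lemma}
\begin{proof}
The D-modules induced from vector bundles generate $\Dmod(Y)$, so the generation statement follows from \eqref{eq: colimit}. The functor $\Gamma:\QC(Y)\to\C\lMod$ has the continuous right adjoint $\omega_Y[1]\otimes-$. This adjunction can be tensored with $\cA^\flat$, and it shows that $a(V,\cL)$ is dualizable, with dual $a(V^\vee,\cL^\vee\otimes\omega_Y)[1]$.

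Since $Y$ is proper, the transition functors in \eqref{eq: colimit} preserve compact objects. Hence so do the insertion functors \cite[Chapter 1, Corollary 7.2.7]{GR}. The unit is the image of $\C$ for $I=J=\varnothing$, so it is compact.
\end{proof}

\sssec{}
Define $\cA$ as the quotient of $\cA^\flat$ by the objects $a(V,\cN^i)$, where $V$ has weight $w$ and $w+i\not\equiv0\bmod N$. Tensor functors $\cA\to\cB$ then correspond to \emph{weight-preserving} tensor functors $\Rep(H)\to\cB\otimes\Dmod(Y)$. In particular, the universal local system defines
\[\Loc:\cA\to\QC(\LSH).\]

\begin{rmk}\label{rmk: GL}
The conjecture in \cite{GL} is phrased with the non-unital monoidal category $\on{Fact}(\Rep(H))^\epsilon_{\cG_Z}(\on{Ran})$. The sign $\epsilon$ only affects its commutativity constraint. This category is the colimit, over surjections of nonempty finite sets, of the summands of the terms of \eqref{eq: colimit} in which the weights cancel. It therefore maps to $\cA$, compatibly with $\Loc$ and with the Hecke action. So it is enough to prove the conjecture for $\cA$.
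\end{rmk}

\subsection{The object $a_0$}
Fix a faithful self-dual representation $V_0$ of $H$, of dimension $n_0$. Every finite-dimensional representation is a summand of a sum of tensor powers of $V_0$. Put $\cL_0=\bigoplus_{i=i_0}^{i_0+N-1}\cN^i$.

\begin{lemma}\label{lem: bounded}
For $i_0$ large, $H^1(Y,\cL_0\otimes\cL_0)=0$, and there is $r\ge0$ with the following property. For every field $K\supset\C$ and every $\sigma\in\LSH(K)$, the bundle $\cE=(V_0)_\sigma$ satisfies
\[H^1(Y_K,\cE\otimes\cL_0)=0,\qquad\dim H^0(Y_K,\cE\otimes\cL_0)=r,\]
and the evaluation map $H^0(Y_K,\cE\otimes\cL_0)\otimes\cL_0^\vee\to\cE$ is surjective.
\end{lemma}
\begin{proof}
The weight component $\cE_w$ is a flat bundle whose rank is the dimension of the weight $w$ part of $V_0$. It has degree $0$, and so does each horizontal subbundle. A proper nonzero step $\cE'$ of its Harder--Narasimhan filtration has positive degree, so it is not horizontal. The connection thus gives a nonzero linear map $\cE'\to(\cE_w/\cE')\otimes\omega_Y$. It follows that consecutive slopes differ by at most $2g-2$, where $g$ is the genus of $X$. So the slopes are bounded independently of $K$ and $\sigma$.

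For $w+i\equiv0$, the bundle $\cE_w\otimes\cN^i$ descends to $X_K$, with rank and degree independent of $\sigma$. For large $i$ all its slopes exceed $2g-1$, so it is globally generated and has no $H^1$. Riemann--Roch gives $r$. If there is no $\sigma$, we take $r=0$.
\end{proof}

We fix such $i_0$ and $r$, and put $a_0=a(V_0,\cL_0)$. By the lemma, $\Loc(a_0)$ is a vector bundle of rank $r$.

\section{Action of twisted factorization homology}

The goal of this section is the following result, which implies Theorem \ref{thm: intro presentation} by Sect.~\ref{sssec: quotients}.

\begin{thm}\label{thm: presentation}
\begin{enumerate}
\item For every partition $\lambda$, the object $\wedge^{r+1}a_0$ vanishes in $\cA/(\Sch^\lambda a_0)$.
\item The functor $\Loc$ induces an equivalence $\cA/(\wedge^{r+1}a_0)\simeq\QC(\LSH)$.
\end{enumerate}
\end{thm}

The quotients of $\cA$ come with no $t$-structure, so Tannaka duality does not apply to them directly. We construct a cover on which the tautological functor takes values in vector bundles, and then descend.

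\subsection{Local systems over non-connective rings}

\sssec{}
Fix an \'etale surjection $Y'\to Y$ from a smooth affine curve, with a trivialization of $\cN$ on $Y'$. An object of $\cB\otimes\Dmod(Y)$ is \textbf{locally projective} if its image in $\cB\otimes\QC(Y')$ is a retract of a finite sum of copies of the unit.

For any cdga $R$, let $\cZ(R)$ be the space of weight-preserving tensor functors $F:\Rep(H)\to R\lMod\otimes\Dmod(Y)$ such that $F(V_0)$ is locally projective. Then $F(V)$ is locally projective for every finite-dimensional $V$. If $R$ is connective, $\cZ(R)=\LSH(R)$.

\begin{lemma}\label{lem: truncation}
For every cdga $R$, the map $\LSH(\tau^{\le0}R)\to\cZ(R)$ is an equivalence.
\end{lemma}
\begin{proof}
Put $R'=\tau^{\le0}R$. Since $H$ is reductive, a tensor functor out of $\Rep(H)$ is the same as a $\C$-linear additive symmetric monoidal functor on finite-dimensional representations. So it suffices to show that extension of scalars from $R'$ to $R$ is an equivalence on the $\infty$-categories of locally projective objects.

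View these objects as modules over $R'$ or $R$ in $\Dmod(Y)$. Extension of scalars, from connective $R'$-modules to $R$-modules, has the right adjoint $\tau^{\le0}$. Both functors commute with passage to $\QC(Y')$, where they exchange $R'\otimes\cO(Y')$ and $R\otimes\cO(Y')$. Hence both preserve local projectivity, and the unit and counit are isomorphisms on locally projective objects.
\end{proof}

\begin{lemma}\label{lem: at a point}
Let $\K$ be a periodic field with $H^0(\K)=K$, and let $F:\Rep(H)\to\K\lMod\otimes\Dmod(Y)$ be a weight-preserving tensor functor. There is $\sigma\in\LSH(K)$ such that
\[H^*(\oblv F(V_0))=(V_0)_\sigma[\beta^{\pm1}].\]
The image of $a_0$ is a free $\K$-module of rank $r$, and its $H^0$ is $H^0(Y_K,(V_0)_\sigma\otimes\cL_0)$.
\end{lemma}
\begin{proof}
The object $F(V_0)|_{Y'}$ is dualizable, so it is a perfect module over $\K\otimes\cO(Y')$. The cohomology ring $\cO(Y'_K)[\beta^{\pm1}]$ is Noetherian. Thus the even and odd cohomology of $F(V_0)|_{Y'}$ are finitely generated $\cO(Y'_K)$-modules. They carry connections, so they are projective. It follows that $F(V_0)|_{Y'}=Q_0\oplus Q_1[1]$, with $Q_0$ and $Q_1$ retracts of finite free modules.

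The object $\wedge^{n_0+1}F(V_0)|_{Y'}$ is zero and contains a shift of $\Sym^{n_0+1}Q_1$. So $Q_1=0$, and $F\in\cZ(\K)$. Lemma \ref{lem: truncation} and the map $\tau^{\le0}\K\to K$ give $\sigma$. The last assertion follows from Lemma \ref{lem: bounded} and the hypercohomology spectral sequence.
\end{proof}

\subsection{Construction of a cover}
Fix $\lambda$ and put $\cB=\cA/(\Sch^\lambda a_0)$. Let $F:\Rep(H)\to\cB\otimes\Dmod(Y)$ be the tautological functor, and let $\cE=\oblv F(V_0)$.

\begin{lemma}\label{lem: all Schur finite}
Every $a(V,\cL)$ is Schur-finite in $\cB$.
\end{lemma}
\begin{proof}
Let $\cT\subset\cB$ be the subcategory of Schur-finite objects. It is thick and stable under tensor products. It contains the summands $\Gamma(Y,\cE\otimes\cN^i)$ of $a_0$, for $i_0\le i<i_0+N$. The cone of
\[\Gamma(Y,\cE\otimes\cN^i)\to\Gamma(Y,\cE\otimes\cN^{i+N})\]
is a summand of the fiber of $\cE$ at a point above $x$, and this fiber is killed by $\wedge^{n_0+1}$. Hence $\Gamma(Y,\cE\otimes\cN^i)\in\cT$ for all $i$, and so $\Gamma(Y,\cE\otimes\cL)\in\cT$ for every perfect complex $\cL$.

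The direct image of $\cO_Y$ under the diagonal is compact in $\QC(Y)\otimes\QC(Y)$. So it lies in the thick subcategory generated by external products of perfect complexes. Applying the corresponding integral transform to $\cE$, we see that $\cE$ lies in the thick subcategory of $\cB\otimes\QC(Y)$ generated by the objects $b\boxtimes\cL$, with $b\in\cT$ and $\cL$ perfect. This subcategory is stable under tensor products, so it contains every $\oblv F(V)$. Finally, $\Gamma(Y,-\otimes\cL)$ sends it into $\cT$.
\end{proof}

Thus Proposition \ref{prop: points} applies to $\cB$, and to $\cB_R$ for every commutative algebra $R$.

\sssec{Proof of Theorem \ref{thm: presentation}(1)}
By Lemma \ref{lem: at a point}, $a_0$ is free of rank $r$ at every point of $\cB$. So $\wedge^{r+1}a_0$ vanishes at every point, and so does the cone of the evaluation map $\wedge^ra_0\otimes(\wedge^ra_0)^\vee\to\one$. By Proposition \ref{prop: points}, $\wedge^{r+1}a_0=0$ and $\wedge^ra_0$ is invertible in $\cB$. \qed

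\sssec{Frames}
A theorem of Iwanari \cite[Sect. 3]{Iwa} says that an object with vanishing $\wedge^{r+1}$ and invertible $\wedge^r$ is the image of the standard representation under a unique tensor functor out of $\Rep(\on{GL}_r)$. Apply it to $a_0\in\cB$, and let $R_{\mathrm{fr}}$ be the image of the algebra $\cO(\on{GL}_r)$. Then $\one$ is a direct summand of $R_{\mathrm{fr}}$, and $a_0$ becomes free of rank $r$ in $\cB_{R_{\mathrm{fr}}}$.

Over $R_{\mathrm{fr}}$, evaluation and the self-duality of $V_0$ give maps
\[(\cL_0^\vee)^{\oplus r}\xrightarrow{\ \on{ev}\ }\cE\xrightarrow{\ \on{ev}^\vee\ }\cL_0^{\oplus r}.\]
Let $\phi$ be their composite. Let $\mathbb{M}$ be the affine space of maps $(\cL_0^\vee)^{\oplus r}\to\cL_0^{\oplus r}$ on $Y$. Since $H^1(Y,\cL_0\otimes\cL_0)=0$, the class of $\phi$ is a point of $\mathbb{M}$ with values in the ring $H^0\Hom(\one,R_{\mathrm{fr}})$.

Let $\mathbb{M}^\circ\subset\mathbb{M}$ be the locus of maps of rank $\ge n_0$ at every point of $Y$. It is open because $Y$ is proper. Choose functions $f_1,\dots,f_s$ on $\mathbb{M}$ whose non-vanishing loci have union $\mathbb{M}^\circ$, and put
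\[R=\prod_{i=1}^sR_{\mathrm{fr}}[f_i(\phi)^{-1}].\]

\begin{prop}\label{prop: cover}
\begin{enumerate}
\item The functor $\cB\to\Tot\,\cB_{R^{\otimes(\bullet+1)}}$ is an equivalence.
\item The object $F(V_0)$ becomes locally projective over $R$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) At a point of $\cB_{R_{\mathrm{fr}}}$, the map $\on{ev}$ is surjective by Lemmas \ref{lem: bounded} and \ref{lem: at a point}. So $\phi$ has rank $n_0$ everywhere, and some $f_i(\phi)$ is invertible. By Proposition \ref{prop: points},
\begin{equation}\label{eq: Koszul}
\bigotimes_{i=1}^s\on{cone}(f_i(\phi))=0\quad\text{in }\cB_{R_{\mathrm{fr}}}.
\end{equation}
Hence $R_{\mathrm{fr}}$ is the limit of the finite \v{C}ech diagram of its localizations at nonempty products of the $f_i(\phi)$. The terms of this diagram are $R$-modules, and $\one$ is a summand of $R_{\mathrm{fr}}$. So $\one$ lies in the thick tensor ideal generated by $R$. This implies descent \cite[Proposition 3.22]{Mat}.

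(2) We work in $\cB_R\otimes\QC(Y')$, where $\cL_0$ is trivial. There $\phi$ is a square matrix over the ring $H^0\End(\one)=H^0\Hom(\one,R)\otimes\cO(Y')$. By the definition of $R$, its minors of size $n_0$ generate the unit ideal.

After inverting one of these minors, a composite
\[\one^{\oplus n_0}\to\one^{\oplus rN}\xrightarrow{\on{ev}}\cE\xrightarrow{\on{ev}^\vee}\one^{\oplus rN}\to\one^{\oplus n_0}\]
is invertible. So $\cE=\one^{\oplus n_0}\oplus\cE'$. The complement $\cE'$ is a summand of $\wedge^{n_0+1}\cE=0$. Hence $\on{ev}$ has a section after inverting the minor.

Since $\cE$ is compact, $H^0\Hom(\cE,-)$ commutes with these localizations. The map $H^0\Hom(\cE,\one^{\oplus rN})\to H^0\End(\cE)$ is therefore surjective Zariski locally, and so it is surjective. Thus $\cE$ is a retract of $\one^{\oplus rN}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: presentation}(2)}
Take $\cB=\cA/(\wedge^{r+1}a_0)$. Since $\Loc(a_0)$ is a vector bundle of rank $r$, the functor $\Loc$ induces $\overline{\Loc}:\cB\to\QC(\LSH)$. We construct an inverse $\Psi$.

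\sssec{}
Consider the cosimplicial cdga $R^n=\Hom_{\cB}(\one,R^{\otimes(n+1)})$. Since $\one$ is compact, we have fully faithful tensor functors
\[\iota_n:R^n\lMod\to\cB_{R^{\otimes(n+1)}}\]
with continuous right adjoints. An object of $\cB_{R^{\otimes(n+1)}}\otimes\Dmod(Y)$ lies in the image of $\iota_n\otimes\id$ if and only if the counit is an isomorphism on it. This can be checked after the conservative functor to $\cB_{R^{\otimes(n+1)}}\otimes\QC(Y')$. So the image contains all locally projective objects.

By Proposition \ref{prop: cover}(2), $F$ therefore defines a point of $\Tot\cZ(R^\bullet)$. By Lemma \ref{lem: truncation}, this is a compatible family $\sigma_n\in\LSH(\tau^{\le0}R^n)$. Define
\[\Psi:\QC(\LSH)\xrightarrow{\sigma_\bullet^*}\Tot\big(\tau^{\le0}R^\bullet\lMod\big)\to\Tot\,\cB_{R^{\otimes(\bullet+1)}}\simeq\cB.\]
Tensoring with $\Dmod(Y)$ commutes with limits, so $\Psi\otimes\id$ takes the universal local system to $F$. By the universal property of $\cA$, the functor $\Psi\circ\Loc$ is the quotient functor. Hence $\Psi\circ\overline{\Loc}\simeq\id$ by Sect.~\ref{sssec: quotients}.

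\sssec{}
For the other composite, let $\sigma:S\to\LSH$ be a map from an affine derived scheme. The functor $\sigma^*\overline{\Loc}$ takes $R_{\mathrm{fr}}$ to the functions on the frame bundle of $\sigma^*\Loc(a_0)$. By \eqref{eq: Koszul}, it takes $R$ to the functions on a faithfully flat affine cover $S_0\to S$. Let $S_\bullet$ be its \v{C}ech nerve.

We obtain a map of cosimplicial cdgas $R^\bullet\to\cO(S_\bullet)$. It takes the point of $\cZ(R^n)$ defined by $F$ to $\sigma|_{S_n}$. By naturality of the equivalence in Lemma \ref{lem: truncation}, the map $\tau^{\le0}R^\bullet\to\cO(S_\bullet)$ takes $\sigma_\bullet$ to $\sigma|_{S_\bullet}$. Thus $\sigma^*\overline{\Loc}\,\Psi$ is the pullback functor to $\Tot\QC(S_\bullet)=\QC(S)$, that is, it is $\sigma^*$. This identification is natural in $(S,\sigma)$. Passing to the limit gives $\overline{\Loc}\circ\Psi\simeq\id$. \qed

\section{The metaplectic Hecke action}

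In this section we state the known results on the Satake equivalence that we use, and record two finiteness properties of Hecke functors.

\subsection{Recollection on the Satake equivalence}\label{ssec: Satake}

\sssec{}
A metaplectic parameter $q$ is a pointed map $BG\times X\to B^4A(1)$ of \'etale stacks over $X$. It determines compatible $A$-gerbes on $\Bun_G$ and on the Hecke stacks, and the dual data $(H,\cG_Z)$; see \cite{GL, Zha} and \cite[Sect. 3]{Par}. A superscript $q$ indicates twisting by these gerbes. We put
\[\cC=\Dmod^q(\Bun_G).\]

Let $P$ be a standard parabolic with Levi quotient $M$. The restriction of $q$ to $P$ descends canonically to a parameter for $M$, still denoted $q$. The gerbes for $G$ and $M$ then agree on the stacks attached to $P$. We choose $N$ in Sect.~\ref{sssec: Y} so that the dual gerbes of all standard Levi subgroups, including $G$, are induced from $Y$. In particular they are trivialized on $Y$.

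\sssec{}
Let $\Hecke_{G,I}$ and $\Hecke^{\loc}_{G,I}$ be the global and local $I$-legged Hecke stacks, pulled back from $X^I$ to $Y^I$. We have maps
\[p_1,p_2:\Hecke_{G,I}\to\Bun_G,\quad\ell:\Hecke_{G,I}\to Y^I,\quad\fr:\Hecke_{G,I}\to\Hecke^{\loc}_{G,I}.\]
Trivializing the second bundle in the local Hecke stack gives the affine Grassmannian $\Gr_{G,I}$. A twisted D-module $\cK$ on $\Hecke^{\loc}_{G,I}$ with bounded support defines
\[\sH_{\cK}:\cC\to\cC\otimes\Dmod(Y^I),\qquad\sH_{\cK}(\cF)=(p_2,\ell)_*(p_1^!\cF\otimes\fr^!\cK).\]

Let $\Sat_{G,I}$ be the category of regular holonomic $\cK$ with bounded support which are universally locally acyclic over $Y^I$, and whose $!$-restrictions to the fibers of $\Gr_{G,I}\to Y^I$ are perverse. It is an ordinary category. The Riemann--Hilbert correspondence, followed by the shift $[2|I|]$, identifies it with the Satake category of \cite{Zha} in the form of \cite[Sect. 6.1]{Par}. The statements below are \'etale local on the curve, so they apply to $Y$.

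\sssec{The equivalence}\label{sssec: S1}
By \cite[Theorem 2.3.2]{Zha} (see also \cite{Rei}), there are monoidal functors $V\mapsto\cS_V$ from finite-dimensional representations of $H^I$ to $\Sat_{G,I}$, natural in $I$. Every object of $\Sat_{G,I}$ is a finite sum of objects $\cS_V\otimes\cE$, with $V$ irreducible and $\cE$ a flat bundle on $Y^I$. For irreducible $V$, the endomorphisms of $\cS_V$ are scalars.

The character lattice of the maximal torus of $H$ has finite index in the cocharacter lattice of $G$. The coroots of $H$ are positive rational multiples of the roots of $G$. If $V$ is an irreducible representation of $H$, then $\cS_V$ is supported on the Schubert variety given by the highest weight of $V$. The inertia $\mu_N$ acts on $\cS_V$ by the same character as on $V$.

\sssec{Fusion}\label{sssec: S2}
Let $Y^I_\circ\subset Y^I$ be the locus where the legs have distinct images in $X$. Restriction to $Y^I_\circ$ is fully faithful on $\Sat_{G,I}$. Over $Y^I_\circ$, the local Hecke stack with its gerbe is the product of the one-legged ones, compatibly with permutations of $I$ and with passage to $P$ and $M$. There we have $\cS_{\boxtimes V_i}\simeq\boxtimes\cS_{V_i}$. See \cite[Sect. 1.3]{Zha}.

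\sssec{Constant terms}\label{sssec: S3}
For $\theta\in\pi_1(M)$, let $\sJ^\theta$ be $!$-pullback followed by $*$-pushforward along
\[\Gr_{G,I}\leftarrow\Gr^\theta_{P,I}\to\Gr^\theta_{M,I},\]
where $\theta$ is the total degree. It sends kernels for $G$ to kernels for $M$. Put $\sJ=\bigoplus_\theta\sJ^\theta$. By \cite[Sect. 1.5]{Zha}, there is a homomorphism $h:\pi_1(M)\to\Z$, independent of $I$, such that $\sJ^\theta[h(\theta)]$ sends $\Sat_{G,I}$ to $\Sat_{M,I}$.\footnote{Verdier duality and the exchange of the two bundles each interchange the Satake categories for $q$ and $-q$. The statement holds for all $q$, so it does not depend on these conventions.}

\sssec{The action}\label{sssec: S4}
Convolution makes the kernels act on $\cC\otimes\Dmod(Y^I)$ by $\Dmod(Y^I)$-linear functors, naturally in $I$. The underlying system of correspondences and gerbes is written out in \cite[Sect. 7.2 and 8.3]{Par}, and it does not depend on the sheaf theory. The $\Sat_{G,I}$ are full monoidal subcategories with discrete mapping spaces, so Sect.~\ref{sssec: S1} supplies all the coherence needed to compose with $V\mapsto\cS_V$. Since $H$ is reductive, we get monoidal functors
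\[\Rep(H)^{\otimes I}\to\End(\cC)\otimes\Dmod(Y^I),\qquad V\mapsto\sH_{\cS_V},\]
natural in $I$. By Sect.~\ref{sssec: coHom} they define an action of $\cA^\flat$ on $\cC$. It factors through $\cA$, because $\cS_V$ and $V$ have the same weight. This is the \textbf{Hecke action} of \cite[Sect. 9]{GL}, which we denote by $\star$. By construction,
\begin{equation}\label{eq: action}
\Big(\bigotimes_{i\in I}a(V_i,\cL_i)\Big)\star\cF=\Gamma\Big(Y^I,\oblv\sH_{\cS_{\boxtimes V_i}}(\cF)\otimes(\boxtimes_i\cL_i)\Big),
\end{equation}
compatibly with permutations of $I$.

\subsection{Finiteness of Hecke functors}
Call $\cF\in\cC$ \textbf{locally compact} if its restriction to every quasi-compact open substack is compact.

\begin{lemma}\label{lem: local}
Let $b\in\cA$ be compact.
\begin{enumerate}
\item For every quasi-compact open $U_1\subset\Bun_G$ there is a quasi-compact open $U_2$ such that $\cF|_{U_2}=0$ implies $(b\star\cF)|_{U_1}=0$.
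\item The functor $b\star-$ preserves locally compact objects.
\end{enumerate}
\end{lemma}
\begin{proof}
Property (1) holds for $a(V,\cL)$ because $\cS_V$ has bounded support. It is stable under tensor products, shifts, cones and retracts, so it holds for all compact $b$.

For (2), let $j_i:U_i\to\Bun_G$ be as in (1), and let $\cF'\in\Dmod^q(U_1)$. By adjunction, $b^\vee\star j_{1*}\cF'$ is right orthogonal to the kernel of $j_2^*$. So it lies in the image of $j_{2*}$, and
\[\Hom(j_1^*(b\star\cF),\cF')=\Hom\big(j_2^*\cF,\,j_2^*(b^\vee\star j_{1*}\cF')\big).\]
If $\cF$ is locally compact, the right side commutes with colimits in $\cF'$.
\end{proof}

\section{Schur-finiteness of Hecke functors}

In this section we prove:

\begin{thm}\label{thm: Schur}
Every compact object of $\cA$ is Schur-finite on $\Dmod^q(\Bun_G)$.
\end{thm}

We argue by induction on the semisimple rank, so we assume the theorem for all proper standard Levi subgroups. By Lemma \ref{lem: rigid} and Sect.~\ref{sssec: Schur basics}, it suffices to treat
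\[a=a(V,\cL),\qquad V\text{ irreducible}.\]
We first find a Schur functor of $a$ which kills Eisenstein series. It then kills everything supported on deep strata. The remaining, quasi-compact, part of $\Bun_G$ is treated by counting.

\subsection{Eisenstein series}
Let $P$ be a proper standard parabolic. Consider the maps $\pi_G:\Bun_P\to\Bun_G$ and $\pi_M:\Bun_P\to\Bun_M$. The map $\pi_G$ is schematic and of finite type on each connected component. For $\cF\in\Dmod^q(\Bun_M)$ supported on finitely many components, put $\Eis(\cF)=\pi_{G*}\pi_M^!\cF$.

\begin{prop}\label{prop: Eis}
There is a partition $\lambda$ such that $\Sch^\lambda(a)\star\Eis(\cF)=0$ for all such $\cF$.
\end{prop}

The proof needs two lemmas.

\begin{lemma}\label{lem: filtration}
For $\cK\in\Sat_{G,I}$, the object $\sH_{\cK}(\Eis(\cF))$ has a finite filtration with associated graded $(\Eis\otimes\id)(\sH_{\sJ(\cK)}(\cF))$. It is functorial in $\cK$ and compatible with permutations of $I$.
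\end{lemma}
\begin{proof}
By base change and the projection formula, $\sH_{\cK}(\Eis(\cF))$ is the direct image to $\Bun_G\times Y^I$ of the product of the pullbacks of $\cF$ and $\cK$ to
\[\Bun_P\times_{\Bun_G,\,p_1}\Hecke_{G,I}.\]
Over a field, a $P$-reduction of the first bundle induces a unique $P$-reduction of the second, because $G/P$ is proper. The degree of this reduction gives the usual stratification of the above stack by the substacks $\Hecke^\theta_{P,I}$, $\theta\in\pi_1(M)$. The strata are stable under permutations of $I$, and only finitely many meet the support of $\cK$. We filter by this stratification, using $!$-restrictions and $*$-extensions.

The $\theta$-th graded piece is the direct image along
\[\Hecke^\theta_{P,I}\xrightarrow{\psi}\Hecke^\theta_{M,I}\times_{p_2,\,\Bun_M}\Bun_P\to\Bun_P\times Y^I\xrightarrow{\pi_G\times\id}\Bun_G\times Y^I.\]
The pullback of $\cF$ to $\Hecke^\theta_{P,I}$ comes from $\Hecke^\theta_{M,I}$. By Beauville--Laszlo gluing, $\psi$ is the form of $\Gr^\theta_{P,I}\to\Gr^\theta_{M,I}$ twisted by the second $P$-bundle. So the direct image under $\psi$ is the pullback of $p_1^!\cF\otimes\fr^!\sJ^\theta(\cK)$ from $\Hecke^\theta_{M,I}$. Base change along $\pi_M$ identifies the graded piece with $(\Eis\otimes\id)(\sH_{\sJ^\theta(\cK)}(\cF))$.
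\end{proof}

\sssec{}
Apply Sect.~\ref{sssec: S3}, and Sect.~\ref{sssec: S1} for $M$. We can write
\[\sJ(\cS_V)=\bigoplus_{j=1}^s\cS_{W_j}\otimes\cE_j[h_j].\]
Here $W_j$ is an irreducible representation of the dual group of $M$, and $\cE_j$ is a flat bundle on $Y$. The $j$-th summand lives in a single degree $\theta_j\in\pi_1(M)$, and $h_j=-h(\theta_j)$. For $\mathbf n=(n_1,\dots,n_s)$ put $\fS_{\mathbf n}=\prod_j\fS_{n_j}$ and
\[\cK_{\mathbf n}=\cS_{\boxtimes_jW_j^{\boxtimes n_j}}\otimes\big(\boxtimes_j\cE_j^{\boxtimes n_j}\big)\big[\textstyle\sum_jn_jh_j\big].\]
This kernel is $\fS_{\mathbf n}$-equivariant, by the naturality of the Satake functors in $I$.

\begin{lemma}\label{lem: Jacquet power}
There are characters $\chi_{\mathbf n}$ of $\fS_{\mathbf n}$ and an $\fS_n$-equivariant isomorphism
\[\sJ(\cS_{V^{\boxtimes n}})\simeq\bigoplus_{n_1+\dots+n_s=n}\on{Ind}_{\fS_{\mathbf n}}^{\fS_n}(\chi_{\mathbf n}\otimes\cK_{\mathbf n}).\]
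\end{lemma}
\begin{proof}
In each total degree $\theta$, both sides lie in $\Sat_{M,n}[-h(\theta)]$, because $h$ is additive. By Sect.~\ref{sssec: S2} it is enough to give an equivariant isomorphism over $Y^n_\circ$.

There we have $\cS_{V^{\boxtimes n}}\simeq\cS_V^{\boxtimes n}$. The endomorphisms of this object are scalars, so the equivariant structures on the two sides differ by a character of $\fS_n$. For the same reason, $\cS_{\boxtimes_jW_j^{\boxtimes n_j}}\simeq\boxtimes_j\cS_{W_j}^{\boxtimes n_j}$ equivariantly up to a character of $\fS_{\mathbf n}$. By the K\"unneth formula, $\sJ(\cS_V^{\boxtimes n})=\sJ(\cS_V)^{\boxtimes n}$. Expanding the $n$-th power of the direct sum gives the result, the Koszul signs of the shifts being absorbed in $\chi_{\mathbf n}$.
\end{proof}

\sssec{Proof of Proposition \ref{prop: Eis}}
Consider the Hecke operators $a_j=a(W_j,\cL\otimes\oblv\cE_j)$ for $M$. By the induction hypothesis there is $m$ such that $a_j^{\otimes n}\star\cF'$ has width $\le m$ for all $j$, $n$ and $\cF'$.

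Combine \eqref{eq: action} with Lemmas \ref{lem: filtration} and \ref{lem: Jacquet power}. The object $a^{\otimes n}\star\Eis(\cF)$ has a finite equivariant filtration whose associated graded is a sum of shifts of
\[\on{Ind}_{\fS_{\mathbf n}}^{\fS_n}\Big(\chi_{\mathbf n}\otimes\Eis\big((a_1^{\otimes n_1}\otimes\dots\otimes a_s^{\otimes n_s})\star\cF\big)\Big).\]
By Lemma \ref{lem: width} it has width $\le sm$. So we can take $\lambda$ to be the square partition of side $sm+1$. \qed

\subsection{Deep strata}

\sssec{}
We recall some reduction theory; see \cite[Sect. 7]{DG15} and \cite{DG16}. The Harder--Narasimhan strata $\Bun_G^{(\eta)}$ are locally closed and quasi-compact, and are indexed by dominant rational coweights $\eta$. Every quasi-compact substack lies in an open union of finitely many strata.

Call $\eta$ \textbf{deep} if $\langle\eta,\alpha\rangle>\max(0,2g-2)$ for some simple root $\alpha$. Each connected component contains only finitely many strata which are not deep. Choose an open substack $U\subset\Bun_G$ which contains all of these strata and is quasi-compact on each component.

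Let $\eta$ be deep, and let $P$ be the maximal standard parabolic attached to $\alpha$. Then $\pi_G$ maps $\pi_M^{-1}(\Bun_M^{(\eta)})$ isomorphically onto $\Bun_G^{(\eta)}$. For an $M$-bundle of type $\eta$, the vector bundle associated with the nilradical of $P$ has all slopes $>2g-2$, so it has no $H^1$. Hence $\pi_M$ is a unipotent gerbe over $\Bun_M^{(\eta)}$, and $\pi_M^!$ is an equivalence there. By base change, the $*$-extension of any twisted D-module from a deep stratum has the form $\Eis(\cF)$.

\begin{prop}\label{prop: deep}
There is a partition $\lambda_0$ such that $\Sch^{\lambda_0}(a)\star\cF=0$ for every $\cF\in\cC$ with $\cF|_U=0$.
\end{prop}
\begin{proof}
Let $\lambda_0$ contain the partitions given by Proposition \ref{prop: Eis} for all maximal standard parabolics. (For a torus, $U=\Bun_G$ and $\lambda_0$ is empty.) Then $b=\Sch^{\lambda_0}(a)$ kills all $*$-extensions from deep strata.

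Let $U_1$ be a quasi-compact open substack. Choose $U_2$ as in Lemma \ref{lem: local}(1), and enlarge it to a finite union of strata. Then $(b\star\cF)|_{U_1}=(b\star j_{2*}j_2^*\cF)|_{U_1}$. The object $j_{2*}j_2^*\cF$ is a finite extension of $*$-extensions of the $!$-restrictions of $\cF$ to strata. Since $\cF|_U=0$, only deep strata contribute. So $(b\star\cF)|_{U_1}=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: Schur}}

\sssec{Reduction to one component}
Write $\cC=\prod_{\gamma\in\pi_1(G)}\cC^\gamma$ according to the components of $\Bun_G$. An object of $\cA$ has \emph{degree} $\theta$ if it sends each $\cC^\gamma$ to $\cC^{\gamma+\theta}$. Since $V$ is irreducible, $a$ has a degree.

If $\nu$ is a character of $H$, the fiber of $\sE(\nu)$ at a point of $Y$ is an invertible object of $\cA$. By Sect.~\ref{sssec: S1}, the characters of $H$ form a subgroup of finite index in the lattice of central cocharacters of $G$. So the degrees of these invertible objects form a subgroup $\Pi\subset\pi_1(G)$ of finite index.

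If $\Sch^\mu(a)$ kills $\cC^\gamma$, then it kills $\cC^{\gamma'}$ for all $\gamma'\in\gamma+\Pi$, because $\cA$ is commutative. It therefore suffices to fix $\gamma$ and find a Schur functor of $a$ which kills $\cC^\gamma$. Indeed, we can then take a partition which contains those found for a set of representatives of $\pi_1(G)/\Pi$.

Choose $m\ge1$ and an invertible object $u$ such that
\[c=a^{\otimes m}\otimes u\]
has degree $0$. Let $j:U^\gamma\to\Bun_G^\gamma$ be the part of $U$ in the component $\gamma$.

\sssec{A generator}
There is a locally compact $\cQ\in\cC^\gamma$ such that $j^*\cQ$ generates $\Dmod^q(U^\gamma)$. To see this, apply Proposition \ref{prop: generator} to the total space of the gerbe over $U^\gamma$. The generator lies in the thick subcategory generated by finitely many induced objects, so we may take it to be induced from a coherent sheaf. Extend this sheaf, one step at a time along an exhaustion by quasi-compact opens, to a coherent sheaf on the gerbe over $\Bun_G^\gamma$. Let $\cQ$ be the component of the induced D-module on which $A$ acts tautologically.

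By Lemma \ref{lem: local}(2), $j^*(c\star\cQ)$ is compact. So there is $C\ge1$ such that
\begin{equation}\label{eq: C}
j^*(c\star\cQ)\text{ is a retract of an iterated extension of $C$ shifts of }j^*\cQ.
\end{equation}

\sssec{Admissible objects}
Call $b\in\cA$ \textbf{admissible} if it has the form
\[b=\Sch^{\lambda_0}(a)\otimes\Sch^{\lambda_1}(a)\otimes\dots\otimes\Sch^{\lambda_t}(a)\otimes u^{\otimes n},\qquad\textstyle\sum_{i=0}^t|\lambda_i|=mn,\]
with $\lambda_0$ as in Proposition \ref{prop: deep}. An example is $\Sch^{\lambda_0}(a)^{\otimes m}\otimes u^{\otimes|\lambda_0|}$. An admissible $b$ is compact and has degree $0$, and $b\otimes c$ is again admissible.

By Proposition \ref{prop: deep} and the commutativity of $\cA$, an admissible $b$ kills every $\cF\in\cC^\gamma$ with $j^*\cF=0$. So the continuous endofunctor $T_b=j^*(b\star j_*(-))$ of $\Dmod^q(U^\gamma)$ satisfies
\begin{equation}\label{eq: Tb}
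j^*(b\star\cF)=T_b(j^*\cF)\qquad\text{for all }\cF\in\cC^\gamma.
\end{equation}
Put $\cQ_b=j^*(b\star\cQ)$. This object is compact by Lemma \ref{lem: local}(2), so Sect.~\ref{sssec: multiplicity} applies to it.

\begin{lemma}\label{lem: drop}
If $b$ is admissible and $\cQ_b\ne0$, there is an admissible $b'$ with $\dim\cQ_{b'}<\dim\cQ_b$.
\end{lemma}
\begin{proof}
Let $d=\dim\cQ_b$. Apply $T_b$ to \eqref{eq: C} and use \eqref{eq: Tb}. We find that $\cQ_{b\otimes c}$ is a retract of an iterated extension of $C$ shifts of $\cQ_b$. The same holds with $b$ replaced by any $b\otimes c^{\otimes n}$. By induction,
\[\dim\cQ_{b\otimes c^{\otimes n}}\le d,\qquad e_d(\cQ_{b\otimes c^{\otimes n}})\le C^ne_d(\cQ_b).\]

For a partition $\lambda$ of $mn$, the object $b_\lambda=b\otimes\Sch^\lambda(a)\otimes u^{\otimes n}$ is admissible. It occurs in $b\otimes c^{\otimes n}$ as a direct summand with multiplicity $\dim\rho_\lambda$. Hence
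\[\dim\rho_\lambda\cdot e_d(\cQ_{b_\lambda})\le C^ne_d(\cQ_b).\]
There are at most $2^{mn}$ partitions of $mn$, and $\sum_\lambda(\dim\rho_\lambda)^2=(mn)!$. So for $n$ large, some $\lambda$ satisfies $\dim\rho_\lambda>C^ne_d(\cQ_b)$. For this $\lambda$, the non-negative integer $e_d(\cQ_{b_\lambda})$ is zero. Take $b'=b_\lambda$.
\end{proof}

\sssec{}
Applying Lemma \ref{lem: drop} finitely many times, we obtain an admissible $b$ with $\cQ_b=0$. The functor $T_b$ then kills the generator $j^*\cQ$, so $T_b=0$. By \eqref{eq: Tb}, $j^*(b\star\cF)=0$ for all $\cF\in\cC^\gamma$. Since $b$ kills the kernel of $j^*$, the object $b\otimes b$ kills $\cC^\gamma$.

Up to an invertible factor, $b\otimes b$ is a tensor product of Schur functors of $a$. By Sect.~\ref{sssec: Schur basics} it contains some $\Sch^\mu(a)$ as a summand, and $\Sch^\mu(a)$ kills $\cC^\gamma$. \qed[Theorem \ref{thm: Schur}]

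\section{Construction of the spectral action}

\subsection{Proof of Theorem \ref{thm: main}}
By Theorem \ref{thm: Schur}, some $\Sch^\lambda(a_0)$ acts by zero on $\cC$. So the Hecke action factors through $\cA/(\Sch^\lambda a_0)$. By Theorem \ref{thm: presentation}(1), $\wedge^{r+1}a_0$ acts by zero. By Theorem \ref{thm: presentation}(2) and Sect.~\ref{sssec: quotients}, the action factors uniquely through $\Loc:\cA\to\QC(\LSH)$.

In particular the kernel of $\Loc$ acts by zero. In view of Remark \ref{rmk: GL}, this proves \cite[Conjectures 9.6.2 and 9.6.3]{GL} over $\C$. \qed

\subsection{Betti sheaves}
Let $\Shv^q(\Bun_G)$ be the category of all twisted sheaves of $\C$-vector spaces in the analytic topology, as in \cite{Par}. For a finite-dimensional representation $V$ of $H^I$, let $\cS^B_V$ be the Betti Satake sheaf, and put
\[\sH^B_V(\cF)=(p_2,\ell)_!(p_1^*\cF\otimes\fr^*\cS^B_V).\]
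In this subsection $\Gamma$ denotes Betti cohomology along $Y^I$, and $\otimes$ is the usual tensor product on Betti sheaves.

\begin{cor}\label{cor: Betti}
Let $\Sigma$ be a group of permutations of a finite set $I$. Let $V$ be a finite-dimensional representation of $H^I$ and $\cM$ a bounded constructible complex on $Y^I$, both $\Sigma$-equivariant. Suppose that
\[\Gamma(Y^I,V_\sigma\otimes\cM)^\Sigma=0\]
for every $\cG_Z$-twisted $H$-local system $\sigma$ over $\C$. Then
\[\Gamma(Y^I,\sH^B_V(\cF)\otimes\cM)^\Sigma=0\qquad\text{for every }\cF\in\Shv^q(\Bun_G).\]
\end{cor}
\begin{proof}
Let $\cM^{\dR}$ be the regular holonomic complex corresponding to $\cM$. Let $b\in\cA$ be the $\Sigma$-invariant part of the de Rham cohomology of $\sE^{\otimes I}(V)\otimes\cM^{\dR}$ along $Y^I$. Since $\cM^{\dR}$ is compact, so is $b$. The perfect complex $\Loc(b)$ vanishes at all $\C$-points, by the hypothesis and the Riemann--Hilbert correspondence. The stack $\LSH$ is locally of finite type, so $\Loc(b)=0$. By Theorem \ref{thm: main}, $b$ acts by zero on $\cC$.

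Let $\Phi$ be the functor of $\cF$ in the statement. Smooth locally on $\Bun_G$, the support of the kernel in the Hecke stack is the product of $\Bun_G$ with a closed subscheme of $\Gr_{G,I}$. The Satake sheaf is universally locally acyclic over $Y^I$, and $p_2$ is proper on its support. Hence the Riemann--Hilbert correspondence identifies $\Phi$ with $b\star-$ on constructible objects. So $\Phi$ kills them.

Now $\Phi$ is the integral transform with kernel
\[\big((p_1,p_2)_!(\fr^*\cS^B_V\otimes\ell^*\cM)\big)^\Sigma\quad\text{on }\Bun_G\times\Bun_G.\]
By base change, the stalks of this kernel are the stalks of $\Phi(\cF)$, where $\cF$ runs over the $!$-pushforwards of $\C$ along maps $\on{Spec}\C\to\Bun_G$. These $\cF$ are constructible. So the kernel is zero, and $\Phi=0$.
\end{proof}

\begin{ex}
Let $V$ be an irreducible representation of $H$. Let $E$ be an irreducible local system on $Y$ whose weight is opposite to that of $V$, with $\on{rk}E>\dim V$. For every $\sigma$, the complex $\Gamma(Y,V_\sigma\otimes E)$ lies in degree $1$ and has dimension $(2g-2)\dim V\on{rk}E$. So its $d$-th symmetric power vanishes for larger $d$. By Corollary \ref{cor: Betti}, the averaging functor
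\[\cF\mapsto\Gamma\big(Y^d,\sH^B_{V^{\boxtimes d}}(\cF)\otimes E^{\boxtimes d}\big)^{\fS_d}\]
is zero on $\Shv^q(\Bun_G)$ for $d>(2g-2)\dim V\on{rk}E$. For $G=\on{GL}_n$, trivial $q$ and the standard representation, this is the complex case of the vanishing theorem of \cite{Gai04}.
\end{ex}

\begin{ex}
Suppose that $\LSH$ is empty, as happens when $X=\mathbb{P}^1$ and $\cG_Z$ is nontrivial. Theorem \ref{thm: main} gives $\Dmod^q(\Bun_G)=0$, and Corollary \ref{cor: Betti} with $I=\varnothing$ gives $\Shv^q(\Bun_G)=0$.
\end{ex}

\appendix

\section{Points of Schur-finite categories}\label{app: points}

We prove Proposition \ref{prop: points}. The argument is Deligne's \cite[Sect. 2]{Del}, transposed to DG categories; compare \cite{Hys}. We use repeatedly that, when the unit is compact, a filtered colimit of nonzero commutative algebras is nonzero.

\subsection{Splitting off a line}

\begin{lemma}\label{lem: line}
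Let $b\ne0$ be a dualizable object in a tensor category with compact unit. There is a commutative algebra $R\ne0$ such that the $R$-module $R\otimes b$ has $R$ or $R[1]$ as a direct summand.
\end{lemma}
\begin{proof}
Suppose that $\Sym^nb=0$ and $\wedge^{n'}b=0$ for some $n$ and $n'$. Every large partition has a long row or a long column, so a tensor power of $b$ vanishes. This is impossible, because $b$ is a retract of $b\otimes b^\vee\otimes b$. After replacing $b$ by $b[-1]$ if necessary, we may thus assume that $\Sym^nb\ne0$ for all $n$.

Let $\delta:\one\to b\otimes b^\vee\to\Sym(b\oplus b^\vee)$ be given by coevaluation. Then $\delta^n$ is the coevaluation of $\Sym^nb$, which is nonzero. Since $\one$ is compact, $R=\Sym(b\oplus b^\vee)[\delta^{-1}]$ is nonzero. The maps $b^\vee\to R$ and $b\to R$ give $R$-linear maps $R\to R\otimes b\to R$. Their composite is $\delta$, which is invertible.
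\end{proof}

\subsection{Proof of Proposition \ref{prop: points}}

\sssec{}
Let $b\ne0$ be dualizable. By Lemma \ref{lem: line} we may extend scalars and assume that $b$ has $\one$ or $\one[1]$ as a summand. It is then nonzero at every point, so it is enough to find one point.

Let $g$ be one of the generators, with $\Sch^\lambda(g)=0$. Repeated use of Lemma \ref{lem: line} gives nonzero algebras $R$ with
\[R\otimes g=R^{\oplus k}\oplus R[1]^{\oplus l}\oplus g',\]
and we can increase $k+l$ as long as $g'\ne0$. If $k$ or $l$ is at least $|\lambda|$, then $\Sch^\lambda(\C^k\oplus\C[1]^l)\ne0$, which contradicts $\Sch^\lambda(g)=0$. So the process stops with $g'=0$.

By transfinite induction over the generators, we get $R\ne0$ over which each generator is a finite sum of shifts of the unit. Then $\cB_R$ is generated by its compact unit. Hence it is the category of modules over a nonzero cdga $R'$.

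\sssec{}
It remains to map $R'$ to a periodic field. First tensor $R'$ with $\C[\beta^{\pm1}]$. Let $y$ be a homogeneous cohomology class which is not invertible. Form the pushout $R'\otimes_{\C[y]}\C$, where $\C[y]$ is the free cdga on a class of the degree of $y$. We claim that it is nonzero. If $y$ is even, the pushout is the cone of $y$. If $y$ is odd, $\C[y]$ is an extension of two shifts of $\C$, so $R'$ is an extension of two shifts of the pushout.

Well-order the homogeneous classes of $R'$, and kill in turn each one which has not become invertible. Repeat this procedure countably many times and take the colimit. We obtain a nonzero cdga in which every homogeneous class is zero or invertible. Odd classes square to zero, so they vanish. The result is a periodic field. \qed

\section{Compact generators}\label{app: generator}

We prove Proposition \ref{prop: generator}; compare \cite{BGR}.

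\subsection{Proof of Proposition \ref{prop: generator}}

\sssec{}
We may assume that $\cY$ is reduced and nonempty, and we use Noetherian induction. Let $j:\cY^\circ\to\cY$ be a nonempty open substack, with closed complement $i:\cY'\to\cY$. Suppose that $\Dmod(\cY^\circ)$ and $\Dmod(\cY')$ have compact generators $\cQ^\circ$ and $\cQ'$.

As in Sect.~\ref{sssec: Dmod}, these categories are compactly generated by objects induced from coherent sheaves. So we may take $\cQ^\circ$ to be induced from a coherent sheaf. Extending that sheaf, we get a compact $\cQ$ with $j^*\cQ=\cQ^\circ$. The object $\cQ\oplus i_*\cQ'$ is compact. If $\cF$ is right orthogonal to it, then $i^!\cF=0$. So $\cF=j_*j^*\cF$, and $\Hom(\cQ^\circ,j^*\cF)=0$ gives $\cF=0$. Thus it suffices to find one nonempty open substack with a compact generator.

\sssec{}
After shrinking, $\cY$ is a gerbe over an integral smooth affine scheme. Over a finite extension of the function field of that scheme, the gerbe is the classifying stack of an affine algebraic group. After a further finite extension, the reductive quotient of the identity component of this group is split. Spreading out, and shrinking again, we obtain a diagram
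\[\cY\xleftarrow{\ f\ }\widetilde{\cY}\xrightarrow{\ f'\ }S\times BL.\]
Here $f$ is finite, \'etale and surjective, $f'$ is a unipotent gerbe, $S$ is a smooth affine scheme, and $L$ is a connected reductive group. (See also \cite[Sect. 10.3]{DG13}.)

The functor $f'^!$ identifies $\Dmod(\widetilde{\cY})$ with $\Dmod(S)\otimes\Dmod(BL)$. The first factor is the category of modules over the ring of differential operators on $S$. The second is the category of modules over the algebra of chains on $L$ \cite[Sect. 7.2]{DG13}. So $\Dmod(\widetilde{\cY})$ has a compact generator. Its image under $f_*$ is a compact generator of $\Dmod(\cY)$, because $f_*$ is left adjoint to the continuous conservative functor $f^!$. \qed

\end{document}
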